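\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Aks}{\mathcal A_{k,s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Furstenberg--S\'ark\"ozy for sums of $k$-th powers]{The Furstenberg--S\'ark\"ozy theorem for sums of $k$-th powers: a saving of order $s/k^2$}
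\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11B30; Secondary 11L15, 11P55}
\keywords{S\'ark\"ozy's theorem, van der Corput property, circle method}

\begin{abstract}
Let $1\le s\le k$, and let $A\subset[N]$ have no two elements differing by a sum of $s$ positive $k$-th powers. We prove that $|A|\ll_k N^{1-cs/k^2}$, with $c>0$ absolute, whenever $k$ is odd or $s\ge3$. For $s=2$ and even $k$ the saving is smaller by a factor $\log^3k$. Kalogirou, Lott, Magyar and Singha Roy had obtained a saving of order $s/k^3$, for odd $k$ and even $s$. When $k+1$ is prime and $s\asymp k$, our saving has the best possible order.
\end{abstract}
\maketitle

\section{Introduction}

Answering a question of Lov\'asz, Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar} showed that a set $A\subset[N]$ with no nonzero square difference has size $o(N)$. Green and Sawhney \cite{GS} obtained the bound $N\exp(-c\sqrt{\log N})$. Their method was extended to intersective polynomials by Adajar et al.\ \cite{Ada}, and their bound was sharpened by Fan and Lott \cite{FLsq}. Recent preprints of OpenAI \cite{OAI1,OAI2} give $|A|\ll N^{1-c_k}$ for every intersective polynomial of degree $k$. That exponent is very small: for cubes it is computed in \cite{FLMMR} to be less than $(1201!)^{-48001}$. The van der Corput method gives much better exponents in some cases. Fan and Lott \cite{FLtwo} obtained $N^{7/8+\eps}$ for sums of two squares, and Fan, Lott, Magyar, Matolcsi and Ruzsa \cite{FLMMR} obtained $N^{59/60+\eps}$ for cubes.

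This paper concerns the forbidden differences
\[
\Aks=\{x_1^k+\dots+x_s^k:\ x_1,\dots,x_s\in\N\},\qquad \N=\{1,2,\dots\}.
\]
Write $D_{k,s}(N)$ for the largest size of a set $A\subset[N]$ with $(A-A)\cap\Aks=\emptyset$. For odd $k$ and even $s\le k$, Kalogirou, Lott, Magyar and Singha Roy \cite[Theorem 1.1]{KLMS} proved that
\begin{equation}\label{eq:old}
D_{k,s}(N)\ll N^{1-\frac1k\min\{s\sigma_k,\,1/2\}+\eps},\qquad \sigma_k=\max\Big\{2^{1-k},\frac1{k(k-1)}\Big\}.
\end{equation}
The saving in \eqref{eq:old} has order $s/k^3$. We gain a factor of order $k$, and for $s\ge3$ we remove both parity conditions.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $k\ge2$ and $1\le s\le k$. If $k$ is odd or $s\ge3$, then
\[
D_{k,s}(N)\ll_k N^{1-cs/k^2}.
\]
If $k$ is even, then $D_{k,2}(N)\ll_k N^{1-c/(k^2\log^3k)}$.
\end{thm}

This improves \eqref{eq:old} for all sufficiently large $k$ and every $s$ allowed there. We have not optimized $c$, and for small $k$ the bound \eqref{eq:old} remains the better one.

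The greedy algorithm gives $D_{k,s}(N)\gg N^{1-s/k}$, as noted in \cite{KLMS}. One might hope that $s/k$ is the true saving, at least in order of magnitude. For general $k$ this is false.

\begin{thm}\label{thm:lower}
Let $k\ge2$ and $s\ge1$.
\begin{enumerate}
\item[(a)] If $\cP$ is a nonempty set of primes $p>s$ with $p-1\mid k$, then $D_{k,s}(N)\gg_k N^{1-\tau}$, where
\[
\tau=\frac1k\min\Bigg\{1,\ \frac{\log(k+1)+\sum_{p\in\cP}\log\frac p{p-s}}{\sum_{p\in\cP}\log p}\Bigg\}.
\]
\item[(b)] If $k$ is odd, then $D_{k,2}(N)\gg_k N^{1-1/k}$.
\end{enumerate}
\end{thm}

Part (a) adapts the digit constructions of Ruzsa \cite{Ruz} and Younis \cite{You} and the rank functions of Krachun \cite{Kra}. Together, the two theorems give
\[
N^{1-1/k}\ll_k D_{k,s}(N)\ll_k N^{1-cs/k^2}\qquad(k+1\text{ prime},\ 3\le s\le k).
\]
For these $k$, the order of the saving is therefore determined when $s\asymp k$. The linear dependence on $s$ also appears to be necessary. For fixed $H$, the prime tuples conjecture gives infinitely many $k$ such that $k/j+1$ is prime for all $j\le H$. For these $k$ and $s=\lfloor k/(2H)\rfloor$, part (a) has $\tau=(2+o(1))s/k^2$.

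For odd $k$ we do not reach the order $s/k$, and we do not know whether it is correct. By the pigeonhole principle, a bound $D_{k,s}(N)\ll N^{1-\tau}$ implies that every real $\alpha$ satisfies $\|\alpha n\|\ll N^{-\tau}$ for some $n\in\Aks\cap[N]$. Already for $s=2$, the order $s/k$ would thus give $\min_{1\le x,y\le X}\|\alpha(x^k+y^k)\|\ll X^{-c}$ with $c$ independent of $k$. To our knowledge this is open.

Like \cite{KLMS}, we use the van der Corput method, which originates with Kamae and Mend\`es France \cite{KMF}. What we prove is the following.

\begin{thm}\label{thm:vdc}
Let $k,s$ be as in either case of Theorem \ref{thm:main}, and let $\tau$ be the saving stated there. For large $N$ there is a function $\mu:\Aks\cap[N]\to\mathbb R$ such that $\widehat\mu(\alpha)=\sum_n\mu(n)e(\alpha n)$ satisfies
\[
\widehat\mu(0)=1,\qquad \Ree\widehat\mu(\alpha)\ge-C_kN^{-\tau}\quad(\alpha\in\mathbb R).
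\]
\end{thm}

The only case with $s\le k$ left out is that of $s=1$ and even $k$. There no such $\mu$ exists for any $\tau>0$, by the lower bound for squares in \cite[Theorem 1.3]{FLsq}. Theorem \ref{thm:main} follows from Theorem \ref{thm:vdc}: if $(A-A)\cap\Aks=\emptyset$, then orthogonality and Parseval's identity give
\[
0=\frac1{2N}\sum_{j\bmod 2N}\Big|\sum_{a\in A}e\Big(\frac{aj}{2N}\Big)\Big|^2\Ree\widehat\mu\Big(\frac j{2N}\Big)\ge\frac{|A|^2}{2N}-C_kN^{-\tau}|A|.
\]

We now outline the construction of $\mu$. On the minor arcs we need a Weyl exponent of order $1/k$. Classical Weyl sums give order $1/k^2$, and Wooley's estimates for smooth Weyl sums \cite{Woo} give order $1/(k\log k)$. We group the variables into blocks of size at most three and multiply each block by its own random integer $y$, a product of primes from disjoint intervals. Proposition \ref{prop:large} shows that the exponential sum over $y$ has few large values. Chow and Dietmann \cite{CD} recently used such products, together with bounds for the number of large values on a fibre, to remove the factor $\log k$ in Waring's problem; see also Davidson \cite{Dav}. Proposition \ref{prop:large} is a result of the same kind, and the credit for this phenomenon is theirs. We give a self-contained proof of the form we need.

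On the major arcs we need positivity, which in \cite{KLMS} comes from the parities of $k$ and $s$. At large primes we reweight each block so that its local factors become nonnegative. Since $y$ is common to the whole block, it does not disturb this property. The geometric weights used here, and their signed truncation, follow \cite{MR,FLMMR}; a related kernel appears in \cite{OAI2}. At small primes the form may have no nontrivial zero, and we only confine the local factors to sectors, a device used in \cite{FLtwo}. The task is to bound the total angle by an absolute constant without losing more than the saving $s/k^2$ permits. This is Lemma \ref{lem:small}.

\subsection*{Notation and conventions}
We write $e(x)=e^{2\pi ix}$ and $\T=\mathbb R/\Z$, and $\den\xi$ is the reduced denominator of $\xi\in\Q/\Z$. For a vector $\bx$ of any length, $F(\bx)=\sum_ix_i^k$. The sector $\Sigma(\theta)=\{z:|\arg z|\le\theta\}\cup\{0\}$ is a convex cone when $\theta\le\pi/2$. Unless stated otherwise, implied constants may depend on $k$, on $\eps$, and on the integers $J,W$ below, which will be functions of $k$. The real parameter $R$ is large in terms of all of these.

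Since $\mathcal A_{hk,s}\subset\Aks$, in proving Theorem \ref{thm:vdc} we may replace $k$ by $hk$ for a large odd absolute constant $h$. So in Sections \ref{sec:minor}--\ref{sec:complete} we assume that $k$ exceeds a suitable absolute constant and that $s\le k/3$.

\section{The key minor arc estimates}\label{sec:minor}

Fix $J,W\in\N$, and put
\[
b=60k,\qquad n=bJ,\qquad P_0=R^{180},\qquad P_j=R^{(3/k)4^{j/b}}\quad(1\le j\le n).
\]
Let $\cP_j$ be the set of primes $p\equiv1\pmod W$ in $(P_j/2,P_j]$, so that $|\cP_j|\asymp P_j/\log R$. The exponents of $R$ are distinct, because $60k$ is not a rational power of $2$. Hence the sets $\cP_j$ are disjoint. Choose $p_0,p_0'\in\cP_0$ and $p_j\in\cP_j$ for $1\le j\le n$, uniformly and independently, and set
\[
y=p_0p_0'p_1\cdots p_n,\quad Y=P_0^2P_1\cdots P_n,\quad g(\theta)=\E\,e(\theta y^k),\quad g_0(\theta)=\E\,e(\theta(p_0p_0')^k).
\]
Then $Y\ll y\le Y$ and $y\equiv1\pmod W$.

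Let $u$ be a product of some of these random primes, and let $U$ be the product of the corresponding $P_j$. If $r\le R^{O(1)}$ is coprime to every value of $u$, then
\begin{equation}\label{eq:spread}
\max_a\Prob(u^k\equiv a\bmod r)\ll R^\eps(r^{-1}+U^{-1}).
\end{equation}
Indeed, $u\le U$, each value of $u$ has probability $\ll R^\eps/U$, and the congruence has at most $(2k)^{\omega(r)}$ solutions in reduced classes.

Put $H_p=p^{-k}\Z/\Z$ and $\Xi_j=\bigcup_{p,p'\in\cP_j}(H_p+H_{p'})$. The first lemma says that cancellation survives adaptive perturbations from the sets $\Xi_j$, provided they occur only once every $b$ steps.

\begin{lem}\label{lem:perturb}
Let $1\le j_0\le b$. For $1\le j\le n$ let $\xi_j\in\Xi_j$ be any function of $p_j,\dots,p_n$, with $\xi_j=0$ unless $j\equiv j_0\pmod b$. Define $\zeta_n=0$ and $\zeta_{j-1}=p_j^k\zeta_j+\xi_j$. Then
\[
\E\big(|g_0(\zeta_0)|\,\one_{\den\zeta_0>R^{16}}\big)\ll R^{-7}.
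\]
\end{lem}

\begin{proof}
Fix $p_1,\dots,p_{j_0-1}$, on which no $\xi_j$ depends. For $0\le i<J$ put $j_i=j_0+ib$, $R_i=P_{j_i}^{3k}$, $\rho_i=\zeta_{j_i-1}$ and $r_i=\den\rho_i$. Then $R_{i+1}=R_i^4$ and $R^9\le R_0\le R^{36}$. The set $\Xi_{j_i}$ has at most $R_i$ elements, each with denominator at most $R_i$. Let
\[
u_0=p_0p_0'p_1\cdots p_{j_0-1},\qquad u_i=\prod_{j_{i-1}\le j<j_i}p_j\quad(i\ge1),
\]
so that $\rho_{i-1}=u_i^k\rho_i+\xi_{j_{i-1}}$. The prime factors of $r_i$ lie in $\bigcup_{j\ge j_i}\cP_j$, so $r_i$ is coprime to all values of $u_0,\dots,u_i$. We may apply \eqref{eq:spread} to $u_i$ with $U\ge R_i^5$. For $i\ge1$ this is because $P_{j_{i-1}}^b=R_i^5$, and for $i=0$ because $P_0\ge R_0^5$.

Define nonnegative functions on $\T$ by
\[
V_0(\zeta)=|\E\,e(\zeta u_0^k)|,\qquad V_i^*(\zeta)=\max_{\xi\in\Xi_{j_i}}V_i(\zeta+\xi),\qquad V_i(\zeta)=\E\,V_{i-1}^*(\zeta u_i^k)\quad(i\ge1).
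\]
Then $|g_0(\zeta_0)|=V_0(\rho_0)$ and $\den\zeta_0=r_0$. By induction on $i$,
\begin{equation}\label{eq:cond}
\E\big(V_0(\rho_0)\mid p_{j_i},\dots,p_n\big)\le V_i(\rho_i).
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
V_i(\rho_i)\ll R^\eps/R_0\qquad\text{whenever } i\ge1\text{ and }R_i<r_i\le R_i^5.
\end{equation}

Fix such a value of $\rho_i$ and write $r=r_i$. Let $0\le l<i$, and put $\delta=u_l^k-\tilde u_l^k$, where $\tilde u_l$ is an independent copy of $u_l$. Summing \eqref{eq:spread} over the divisors of $r$ gives $\Prob(\gcd(\delta,r)>R_l^3)\ll R^\eps R_l^{-3}$. Since $x\le R_l^{-1}+R_lx^2$, for every integer $h$ we obtain
\begin{equation}\label{eq:square}
\begin{split}
\max_{\xi\in\Xi_{j_l}}\big|\E\,e(h(\zeta+\xi)u_l^k)\big|
&\le R_l^{-1}+R_l\sum_{\xi\in\Xi_{j_l}}\E\,e(h\delta(\zeta+\xi))\\
&\le O(R^\eps/R_l)+R_l\sum_{\xi\in\Xi_{j_l}}\E\,\one_{\gcd(\delta,r)\le R_l^3}\,e(h\delta(\zeta+\xi)).
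\end{split}
\end{equation}
The last term is a real trigonometric polynomial in $\zeta$, whose coefficients have $\ell^1$ norm at most $R_l^2$.

We deduce, for $0\le l<i$, that
\begin{equation}\label{eq:majorant}
V_l^*(\zeta)\le O(R^\eps/R_0)+\sum_{\gcd(h,r)\le R_l^4}c_l(h)e(h\zeta),\qquad\sum_h|c_l(h)|\le R_l^3,
\end{equation}
with a real trigonometric polynomial on the right. For $l=0$ this is \eqref{eq:square} with $h=1$. For $l\ge1$, the previous case gives
\[
V_l(\zeta+\xi)\le O(R^\eps/R_0)+\sum_h|c_{l-1}(h)|\,\big|\E\,e(h(\zeta+\xi)u_l^k)\big|,
\]
and we apply \eqref{eq:square} to each term. The new error is $\ll R^\eps R_{l-1}^3/R_l\le R^\eps/R_0$. The new $\ell^1$ norm is at most $R_{l-1}^3R_l^2\le R_l^3$. The new frequencies satisfy $\gcd(h\delta,r)\le R_{l-1}^4R_l^3=R_l^4$. This proves \eqref{eq:majorant}.

Take $l=i-1$. As $r>R_{i-1}^4$, no frequency in \eqref{eq:majorant} is divisible by $r$. By \eqref{eq:spread},
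\[
V_i(\rho_i)\ll\frac{R^\eps}r\sum_{a\bmod r}V_{i-1}^*(a/r)\ll R^{2\eps}/R_0,
\]
which gives \eqref{eq:claim}.

Finally, let $I$ be the largest $i\ge1$ with $r_i>R_i$, and let $I=0$ if there is none. The event $I=i$ is determined by $p_{j_i},\dots,p_n$. Since $r_{J-1}\le R_{J-1}$ and $r_i\le r_{i+1}R_i$, we always have $r_I\le R_I^5$. By \eqref{eq:cond} and \eqref{eq:claim}, the event $I\ge1$ contributes $O(R^{\eps-9})$ to the expectation. If $I=0$, then $r_0\le P_0$, so by \eqref{eq:spread} the distribution of $p_0^k$ modulo $r_0$ has squared $\ell^2$ norm $\ll R^\eps/r_0$. Cauchy--Schwarz and Parseval's identity then give $V_0(\rho_0)\ll R^\eps r_0^{-1/2}$. This is $O(R^{\eps-8})$ when $r_0>R^{16}$.
\end{proof}

\begin{prop}\label{prop:large}
The set $\{\theta\in\T:|g(\theta)|\ge3/R\}$ can be covered by $O(R^{2700k})$ intervals of length $Y^{-k}$.
\end{prop}

\begin{proof}
We first sort the large values into types. A \emph{type} is a sequence $(L_j,K_j)_{j=1}^n$ of pairs of powers of $2$, with $1\le L_j\le|\cP_j|$ and $1\le K_j\le P_j^k$. There are $O(R^\eps)$ types. Given a type, put $\pi_j=L_j/|\cP_j|$ and $\Theta_0=\{\theta:|g_0(\theta)|\ge1/R\}$, and define successively
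\begin{align*}
\Theta_j'&=\big\{\theta\in\T:\ L_j\le\#\{p\in\cP_j:p^k\theta\in\Theta_{j-1}\}<2L_j\big\},\\
\Theta_j&=\big\{\theta\in\Theta_j':\ K_j\le\max_{p\in\cP_j}|\Theta_j'\cap(\theta+H_p)|<2K_j\big\}.
\end{align*}
Induction on the number of steps gives
\[
\Prob\big((p_1\cdots p_n)^k\theta\in\Theta_0\big)\le2^n\sum_{\text{types}}\pi_1\cdots\pi_n\,\one_{\Theta_n}(\theta).
\]
The left side is at least $|g(\theta)|-1/R$. So if $|g(\theta)|\ge2/R$, then $\theta\in\Theta_n$ for some type with
\begin{equation}\label{eq:pi}
\pi_1\cdots\pi_n\ge R^{-2}.
\end{equation}
Fix such a type, with $\Theta_n\ne\emptyset$. For $p\in\cP_j$, each fibre of $\theta\mapsto p^k\theta$ contains at most $2K_j$ points of $\Theta_j$. Hence
\begin{equation}\label{eq:measure}
\pi_j\meas\Theta_j\le\E\meas\{\theta\in\Theta_j:p_j^k\theta\in\Theta_{j-1}\}\ll K_jP_j^{-k}\meas\Theta_{j-1}.
\end{equation}
It remains to bound $\prod_jK_j$. By \eqref{eq:pi} we have $\prod_{L_j=1}|\cP_j|\le R^2$, so $\prod_{L_j=1}K_j\le R^{3k}$. For the other indices, fix $1\le j_0\le b$ and let
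\[
\mathcal J=\{j\in[n]:j\equiv j_0\bmod b,\ L_j\ge2\},\qquad K=\prod_{j\in\mathcal J}K_j.
\]
We show that $K\ll R^{38}$.

For $j\in\mathcal J$ and $\theta\in\Theta_j$, choose a prime $p_j^*(\theta)\in\cP_j$ and distinct elements $\eta_j(\theta,a)\in H_{p_j^*(\theta)}$, for $a\in[K_j]$, such that $\theta+\eta_j(\theta,a)\in\Theta_j'$. For $\theta\notin\Theta_j$ put $\eta_j(\theta,a)=0$. Fix $\theta_n\in\Theta_n$. Each of the $K$ labels $\ba\in\prod_{j\in\mathcal J}[K_j]$ defines a random walk, starting at $\theta_n^\ba=\theta_n$, by
\[
\theta_{j-1}^\ba=\begin{cases}p_j^k\big(\theta_j^\ba+\eta_j(\theta_j^\ba,a_j)\big)&\text{if }j\in\mathcal J,\\ p_j^k\theta_j^\ba&\text{otherwise.}\end{cases}
\]
Let $S$ be the random set of labels such that $\theta_j^\ba\in\Theta_j$ for all $j$, and $p_j\ne p_j^*(\theta_j^\ba)$ for all $j\in\mathcal J$. If these requirements hold before step $j$, then at least $L_j/2$ choices of $p_j$ preserve them. By \eqref{eq:pi}, it follows that $\E|S|\gg KR^{-2}$.

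The endpoints $\theta_0^\ba$ with $\ba\in S$ are distinct. Indeed, let $j$ be the largest index at which $\ba,\ba'\in S$ differ. Then $\theta_j^\ba=\theta_j^{\ba'}$, and $\theta_{j-1}^\ba-\theta_{j-1}^{\ba'}$ is a nonzero element of $H_p$, where $p=p_j^*(\theta_j^\ba)$. The later steps multiply this difference by integers coprime to $p$ and add fractions with denominator coprime to $p$, so it stays nonzero.

At most $R^{32}$ points of $\T$ have denominator at most $R^{16}$. Therefore, by Cauchy--Schwarz in the variable $p_0p_0'$,
\[
R^{-2}|S|^2\le\Big(\sum_{\ba\in S}|g_0(\theta_0^\ba)|\Big)^2\le\sum_{\ba,\ba'\in S}|g_0(\theta_0^\ba-\theta_0^{\ba'})|\le KR^{32}+\sum_{\substack{\ba,\ba'\\ \den(\theta_0^\ba-\theta_0^{\ba'})>R^{16}}}|g_0(\theta_0^\ba-\theta_0^{\ba'})|.
\]
For each fixed pair of labels, Lemma \ref{lem:perturb} applies to $\zeta_j=\theta_j^\ba-\theta_j^{\ba'}$. Taking expectations gives $K^2R^{-6}\ll KR^{32}+K^2R^{-7}$, and so $K\ll R^{38}$.

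Multiply this bound over the $60k$ choices of $j_0$, iterate \eqref{eq:measure}, and sum over types. Since $P_1\cdots P_n=YR^{-360}$, we find that
\[
\meas\{\theta:|g(\theta)|\ge2/R\}\ll R^{2+\eps}R^{3k}R^{2280k}R^{360k}Y^{-k}\ll R^{2650k}Y^{-k}.
\]
As $g'\ll Y^k$, every point with $|g|\ge3/R$ is the centre of an interval of length $\asymp R^{-1}Y^{-k}$ on which $|g|\ge2/R$. So any $Y^{-k}$-separated set of such points has $O(R^{2700k})$ elements, and the proposition follows.
\end{proof}

From now on we put
\[
Q=R^{6000k},\qquad\psi(x)=e^{-x^k}/\Gamma(1+1/k).
\]

\begin{cor}\label{cor:minor}
Let $Q\le X\le Y^{1/2}$. Suppose that no fraction $a/q$ with $q\le Q$ satisfies $|\alpha-a/q|\le Q(XY)^{-k}$. Then, uniformly in $\theta\in\T$,
\[
\frac1X\sum_{z\ge1}\psi(z/X)\,|g(\alpha z^k+\theta)|\ll R^{-1}.
\]
\end{cor}

\begin{proof}
The terms with $z>X_1:=X\log R$ are negligible. By Dirichlet's theorem, $\alpha=a/q+\beta$ with $\gcd(a,q)=1$, $q\le4X_1^k$ and $|\beta|\le1/(4qX_1^k)$. Suppose that $z,z'\le X_1$ and $\|\alpha(z^k-z'^k)\|\le Y^{-k}$. Then $\|a(z^k-z'^k)/q\|<1/q$, and hence
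\begin{equation}\label{eq:close}
z^k\equiv z'^k\pmod q,\qquad|\beta|\,|z^k-z'^k|\le Y^{-k}.
\end{equation}

If $q>Q$, discard those $z$ with $\gcd(z^k,q)>q^{1/2}$. For each $d\mid q$, the $z$ with $d\mid z^k$ are the multiples of an integer of size at least $d^{1/k}$. So we discard $O(R^\eps XQ^{-1/(2k)})$ values. Let $z'$ be a remaining value. If $p^f\,\|\,q$ and $p^u\,\|\,z'$ with $ku<f$, then \eqref{eq:close} forces $p^u\,\|\,z$ and confines $z$ to at most $2k$ classes modulo $p^{f-ku}$. Thus $z$ lies in $O(R^\eps)$ classes modulo $q/\gcd(z'^k,q)\ge Q^{1/2}$.

If $q\le Q$, then $|\beta|>Q(XY)^{-k}$, and \eqref{eq:close} gives $|z^k-z'^k|\le X^k/Q$. Discard those $z$ with $z<XQ^{-1/(2k)}$. For the remaining values we get $|z-z'|\le XQ^{-1/2}$.

In both cases, an interval of length $Y^{-k}$ contains $\alpha z^k+\theta$ for $O(R^\eps XQ^{-1/2})$ of the remaining $z$. By Proposition \ref{prop:large}, the number of $z\le X_1$ with $|g(\alpha z^k+\theta)|\ge3/R$ is
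\[
\ll R^\eps X\big(Q^{-1/(2k)}+R^{2700k}Q^{-1/2}\big)\ll X/R.\qedhere
\]
\end{proof}

\section{The key major arc estimates}\label{sec:major}

Call a prime \emph{small} if it is at most $(2k)^6$, and \emph{large} otherwise. We now take $W=\prod_{p\text{ small}}p^2$. Let $\mathcal N$ be the set of positive integers with no large prime factor.

For a probability measure $w$ on $\Z_p^r$, and $\xi\in\Q/\Z$ with denominator a power of $p$, write $\widehat w(\xi)=\int e(\xi F(\bx))\,dw(\bx)$. Call $w$ \emph{admissible} if it has a density that is periodic modulo $p^2$ and vanishes on $p\Z_p^r$. If $x_0$ is a unit and $x$ is uniform on $x_0+p^2\Z_p$, then $x^k$ is uniform on $x_0^k+kp^2\Z_p$, as the $p$-adic logarithm shows. Also $p^k\in kp^2\Z_p$. So for admissible $w$,
\begin{equation}\label{eq:support}
\widehat w(\xi)\ne0\quad\Longrightarrow\quad kp^2\xi=0\quad\Longrightarrow\quad p^k\xi=0.
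\end{equation}
For $0<\gamma<1$ define the probability measure
\[
w^{[\gamma]}=(1-\gamma)\sum_{u\ge0}\gamma^u(p^u)_*w,
\]
where $(p^u)_*w$ is the image of $w$ under $\bx\mapsto p^u\bx$. Let $w$ be admissible, let $\xi\ne0$, and let $u\ge0$ be maximal with $p^{ku}\xi\ne0$. Then \eqref{eq:support} gives
\begin{equation}\label{eq:dilate}
\widehat{w^{[\gamma]}}(\xi)=\gamma^u\big(\gamma+(1-\gamma)\widehat w(p^{ku}\xi)\big).
\end{equation}

Let $U_p(\xi)$ be the mean of $e(\xi x^k)$ over $x\in\Z_p^\times$. It is real if $k$ is odd. It vanishes if $p\nmid k$ and $\den\xi\ge p^2$. Put $d_p=\gcd(k,p-1)$, and let $t_p=(p-1)/d_p$ be the order of the group of nonzero $k$-th powers modulo $p$. We use three known estimates, in which $p\nmid a$.
\begin{itemize}
\item The bound for Gauss sums gives $|U_p(a/p)|\le2d_p/\sqrt p$.
\item The number of $\bx\in\mathbb F_p^r$ with $F(\bx)=a$ differs from $p^{r-1}$ by at most $k^rp^{(r-1)/2}$ (Weil \cite{Wei}).
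\item There are absolute constants $\eta>0$ and $p_*$ such that $|\sum_{x\in G}e(ax/p)|\le|G|p^{-\eta}$ for all $p>p_*$ and all subgroups $G\le\mathbb F_p^\times$ with $|G|>p^{1/4}$ (Bourgain, Glibichuk and Konyagin \cite{BGK}).
\end{itemize}

\begin{lem}\label{lem:largeprimes}
Let $r\in\{2,3\}$, or let $r=1$ and $k$ be odd. For each $d$ coprime to $W$ there is a function $\Delta_{r,d}:\Z^r\to[-d^3,d^3]$, periodic modulo $d$, such that the following holds. For $D\ge1$ put
\[
\Omega_r=\sum_{d\le D,\ \gcd(d,W)=1}\Delta_{r,d}.
\]
For $q=\den\xi$ coprime to $W$, let $\fS_r^D(\xi)$ be the mean value of $\Omega_r(\bz)e(\xi F(\bz))$ on $\Z^r$. Then
\[
\fS_r^D(m^k\xi)=\fS_r^D(\xi)=\fS_r(\xi)+O(q^\eps D^{-1/3})\qquad(m\in\mathcal N),
\]
where $0\le\fS_r(\xi)\le1$, $\fS_r(0)=1$ and $\fS_2=\fS_3$.
\end{lem}

\begin{proof}
Let $p$ be large, and let $\lambda$ be Haar probability measure on $\Z_p^r$. If $r=1$, let $w_p$ be uniform on $\Z_p^\times$. If $r\ge2$, define $w_p$ by choosing $a\in\mathbb F_p^\times$ uniformly, and then choosing $\bx$ uniformly subject to $F(\bx)\equiv a\pmod p$. Weil's estimate shows that this is possible, and that the density of $w_p$ is at most $1+O(p^{-1/2})$. In each case $w_p$ is admissible, periodic modulo $p$ and invariant under multiplication by scalar units. Moreover $\|w_p-\lambda\|\ll p^{-1/2}$ in total variation.

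If $r\ge2$, Hensel's lemma shows that $F(\bx)$ is uniform on $\Z_p^\times$, so $\widehat w_p$ is the same for $r=2$ and $r=3$. In each case, for $\xi\ne0$ the number $\widehat w_p(\xi)$ is real and has modulus at most $2kp^{-1/2}\le p^{-1/3}$. Put $\gamma=p^{-1/3}$ and $\nu_p=w_p^{[\gamma]}$. By \eqref{eq:dilate}, $0\le\widehat\nu_p\le1$. Define $\fS_r(\xi)=\prod_{p\mid q}\widehat\nu_p(\xi_p)$, where $\xi=\sum_p\xi_p$ is the decomposition into fractions with prime power denominators.

Let $f_{p,j}(\bz)=p^{rj}\nu_p(\bz+p^j\Z_p^r)$, and put
\[
\Delta_{r,d}=\prod_{p^j\|d}(f_{p,j}-f_{p,j-1}).
\]
Since $0\le f_{p,j}\le p^{3j}$, we have $|\Delta_{r,d}|\le d^3$. The function $f_{p,j}$ is the density of the measure $(1-\gamma)\sum_{u<j}\gamma^u(p^u)_*w_p+\gamma^j(p^j)_*\lambda$. Hence
\[
\|f_{p,j}-f_{p,j-1}\|_1=\gamma^{j-1}\|(1-\gamma)w_p+\gamma\,(p)_*\lambda-\lambda\|\ll p^{-j/3},
\]
so the mean of $|\Delta_{r,d}|$ is $O(d^{\eps-1/3})$.

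The difference $f_{p,j}-f_{p,j-1}$ has mean zero on every class modulo $p^{j-1}$. So the mean of $\Delta_{r,d}(\bz)e(\xi F(\bz))$ vanishes unless $d\mid q$. The sum of these means over all $d\mid q$ telescopes to $\fS_r(\xi)$, and the terms with $d>D$ contribute $O(q^\eps D^{-1/3})$. Finally $\Delta_{r,d}(m\bz)=\Delta_{r,d}(\bz)$ for $m\in\mathcal N$, which gives the stated invariance.
\end{proof}

For a small absolute constant $c_0\in(0,1)$, put
\begin{equation}\label{eq:kappa}
\kappa=\begin{cases}c_0s/k&\text{if $k$ is odd or }s\ge3,\\ c_0/(k\log^3k)&\text{if $k$ is even and }s=2.\end{cases}
\end{equation}

\begin{lem}\label{lem:small}
If $c_0$ is small enough, then for each small prime $p$ there is an admissible measure $w_p$ on $\Z_p^s$, invariant under multiplication by scalar units, with the following property. The transform of $\nu_p=w_p^{[p^{-\kappa}]}$ takes its values in a sector $\Sigma(\theta_p)$, and $\sum_{p\text{ small}}\theta_p\le\pi/6$.
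\end{lem}

\begin{proof}
All implied constants in this proof are absolute. We may ignore the invariance, because averaging over scalar units preserves admissibility and, by convexity, the sector. Write $\gamma=p^{-\kappa}$. By \eqref{eq:dilate}, it suffices that $\gamma+(1-\gamma)\widehat w_p(\xi)\in\Sigma(\theta_p)$ for all $\xi\ne0$. We use three constructions.

(A) Suppose that $\kappa\log p\le1/4$. Let $w_p$ be uniform on $(\Z_p^\times)^s$, so that $\widehat w_p=U_p^s$. Since $1-\gamma\le\kappa\log p$, the real part of $\gamma+(1-\gamma)\widehat w_p$ is at least $1/2$. We may therefore take
\[
\theta_p=2\kappa\varrho_p\log p,\qquad\varrho_p=\max_{\xi\ne0}|\Imm(U_p(\xi)^s)|.
\]

(B) Suppose that $p\nmid k$ and that $F(\bx_0)\equiv0\pmod p$ for some $\bx_0\not\equiv\mathbf 0$. Let $w_p$ be uniform on $\bx_0+p\Z_p^s$. By Hensel's lemma $F(\bx)$ is uniform on $p\Z_p$. So $\widehat w_p\ge0$, and we may take $\theta_p=0$.

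(C) Suppose that $\vartheta:=\kappa\log p/\log(1+s/2)\le1$. The function $(1-z)^{-\vartheta}$ maps the open unit disc into $\Sigma(\pi\vartheta/2)$. Since the Fej\'er kernel is nonnegative, the Fej\'er mean
\[
f(z)=\sum_{j=0}^sa_jz^j,\qquad a_j=\Big(1-\frac j{s+1}\Big)\binom{j+\vartheta-1}j>0,
\]
maps the closed disc into the same sector. We have $a_0=1$ and
\[
f(1)=\frac1{s+1}\binom{s+\vartheta+1}s=\prod_{i=2}^{s+1}\Big(1+\frac\vartheta i\Big)\ge\Big(1+\frac s2\Big)^{\vartheta}=\gamma^{-1}.
\]
Define $w_p$ as follows. Choose $j\in[s]$ with probability $a_j/(f(1)-1)$. Then take $x_1,\dots,x_j$ uniform on $1+p^2\Z_p$ and the other coordinates uniform on $p\Z_p$, independently. Given $j$, the value $F(\bx)$ is uniform on $j+kp^2\Z_p$. So $\gamma+(1-\gamma)\widehat w_p(\xi)$ equals either $\gamma$ or
\[
\frac{(1-\gamma)f(e(\xi))+(\gamma f(1)-1)}{f(1)-1}.
\]
As $\gamma f(1)\ge1$, we may take $\theta_p=\pi\vartheta/2$.

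Call a small prime \emph{regular} if $p>p_*$, $p\nmid k$ and $t_p>p^{1/4}$. For such a prime and all $\xi\ne0$,
\begin{equation}\label{eq:regular}
|U_p(\xi)|\le p^{-\eta},\qquad|U_p(\xi)|^2\le4d_p/t_p.
\end{equation}
If $t_p\le p^{1/4}$, then $t_p^4\le2kt_p$, so $t_p\le(2k)^{1/3}$. A prime is determined by $t_p$ and the divisor $d_p$ of $k$. Hence the divisor bound gives
\begin{equation}\label{eq:irregular}
\sum_{p\text{ small, not regular}}\log p\ll\sqrt k.
\end{equation}

\emph{Case 1: $s\le\sqrt k$.} Then $\kappa\log p\le1/4$ for every small $p$, and we use (A) throughout. If $k$ is odd, every $\theta_p$ is zero. Let $k$ be even, and let $G$ be the sum of $\varrho_p\log p$ over the regular primes. If $s\ge2/\eta$, then $G\ll1$ by \eqref{eq:regular}. If $3\le s<2/\eta$, then \eqref{eq:regular} gives $\varrho_p\le4p^{-\eta}d_p/t_p$, so
\[
G\ll\sum_{d\mid k}\sum_{t\ge1}d^{1-\eta/2}t^{-1-\eta/2}\ll k\ll k/s.
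\]
If $s=2$, then
\[
G\ll\log k\sum_{d\mid k}\sum_{t\le(2k)^6}\frac dt\ll k\log^3k.
\]
With \eqref{eq:kappa} and \eqref{eq:irregular}, each of these bounds gives $\sum_p\theta_p\ll c_0$.

\emph{Case 2: $s>\sqrt k$.} As $k$ is large, $s$ exceeds both $2/\eta$ and $(2k)^{1/3}$. Construction (B) applies to a prime $p\nmid k$ in each of the following situations.
\begin{itemize}
\item The prime $p$ is regular. By \eqref{eq:regular}, a random vector of units satisfies $F\equiv0\pmod p$ with probability at least $p^{-1}(1-p^{1-\eta s})>0$.
\item We have $2\le t_p\le p^{1/4}$. Then $t_p\le s$, and the $t_p$ nonzero $k$-th powers sum to zero.
\item We have $p\le s$. Take $p$ coordinates equal to $1$ and the rest equal to $0$.
\end{itemize}
Every other small prime is at most $p_*$, or divides $k$, or satisfies $p>s$ and $p-1\mid k$. There are at most $k/s$ primes of the last kind. So the other primes have $\sum\log p\ll(k/s)\log k$. Since $\log(1+s/2)\gg\log k$, their values of $\vartheta$ sum to $O(c_0)$. We may therefore use (C) for them, and again $\sum_p\theta_p\ll c_0$.
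\end{proof}

\section{Completing the proof of Theorems \ref{thm:main} and \ref{thm:vdc}}\label{sec:complete}

\subsection{The weight function}
Recall that $Q=R^{6000k}$, and put
\[
Z=Q^4,\qquad M=R^k,\qquad D=R^{1/8}.
\]
Let $J$ be least with $Y\ge Z^2$; it depends only on $k$. For $J=1$ we have $Y\le R^{1080}$, and increasing $J$ by one multiplies $\log Y$ by at most $5$. Hence $Y\le Z^{10}$. Given a large $N$, define $R$ by $N=(RYZ)^k$. Then
\begin{equation}\label{eq:RN}
R\ge N^{1/(3\cdot10^5k^2)}.
\end{equation}

Split the $s$ coordinates into $\ell\ge s/3$ blocks, of sizes $r_1,\dots,r_\ell$. Every size is $2$ or $3$, unless $s=1$, when there is one block of size $1$. For a block of size $r$, a class $\ba\in(\Z/W\Z)^r$ and $m\in\mathcal N\cap[1,M]$, put
\[
T_r(\alpha;m,\ba)=\Big(\frac{Wm}Z\Big)^r\sum_{\substack{\bz\in\N^r\\ \bz\equiv\ba\ (W)}}\Omega_r(\bz)\,g\big(\alpha m^kF(\bz)\big)\prod_{j=1}^r\psi\Big(\frac{mz_j}Z\Big).
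\]
Here $\Omega_r$ comes from Lemma \ref{lem:largeprimes}, so $|\Omega_r|\le D^4=R^{1/2}$.

In the rest of this section, $w_p$ and $\nu_p$ are the measures of Lemma \ref{lem:small}. Let $w$ be the probability measure on $(\Z/W\Z)^s$ induced by the product of the $w_p$. The numbers $\omega_m=m^{-\kappa}\prod_{p\mid W}(1-p^{-\kappa})$ form a probability distribution on $\mathcal N$. Since $\sum_{m\in\mathcal N}m^{-\kappa/2}$ converges,
\begin{equation}\label{eq:tail}
\sum_{m\in\mathcal N,\ m>M}\omega_m\ll M^{-\kappa/2}=R^{-\kappa k/2}.
\end{equation}
Writing $\ba=(\ba_1,\dots,\ba_\ell)$ according to the blocks, define
\[
\Phi_m(\alpha)=\sum_{\ba\in(\Z/W\Z)^s}w(\ba)\prod_{i=1}^\ell T_{r_i}(\alpha;m,\ba_i),\qquad\Phi(\alpha)=\sum_{m\in\mathcal N,\ m\le M}\omega_m\Phi_m(\alpha).
\]
Expanding each factor $g$ shows that $\Phi$ is an absolutely convergent Fourier series with real coefficients. Its frequencies have the form $\sum_i(my_i)^kF(\bz_i)$, so they lie in $\Aks$. We will prove that
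\begin{equation}\label{eq:goal}
\Phi(0)=1+o(1),\qquad\Ree\Phi(\alpha)\ge-O(R^{-\kappa k/135})\quad(\alpha\in\mathbb R).
\end{equation}

This suffices. A frequency exceeds $N$ only if the sum of $(mz/Z)^k$ over all $s$ coordinates $z$ exceeds $R^k$. The corresponding coefficients have total mass $O(R^{s}e^{-R^k/2})$. Deleting them and renormalizing gives the function $\mu$ of Theorem \ref{thm:vdc}. By \eqref{eq:RN} its saving is at least $10^{-8}\kappa/k$, which has the required order by \eqref{eq:kappa}.

\subsection{The minor arcs}
Fix $\alpha$. Call $m\in\mathcal N\cap[1,M]$ \emph{major} if
\[
|m^k\alpha-a/q|\le Qm^k(YZ)^{-k}\quad\text{for some }a\in\Z,\ 1\le q\le Q,
\]
and \emph{minor} otherwise. Let $m$ be minor. In $T_r$, take absolute values, drop the congruence condition, and apply Corollary \ref{cor:minor} to the sum over $z_1$, with $X=Z/m$ and with $m^k\alpha$ in place of $\alpha$. This gives $T_r\ll R^{1/2}R^{-1}$. Hence
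\begin{equation}\label{eq:minor}
\Phi_m(\alpha)\ll R^{-\ell/2}\le R^{-s/6}\qquad(m\text{ minor}).
\end{equation}
Since $\kappa k\le s$, the inequality in \eqref{eq:goal} follows if every $m$ is minor.

\subsection{The major arcs}
Suppose now that some $m$ is major. Then $\alpha=\xi+\beta$ with $\xi$ rational, $\den\xi\le QM^k$ and $|\beta|\le Q(YZ)^{-k}$. Moreover $\xi=\xi'+\xi''$, where $\den\xi'\in\mathcal N$, and $\den\xi''$ is coprime to $W$ and at most $Q$. Put
\[
v(t)=\int_0^\infty\psi(x)e(tx^k)\,dx=(1-2\pi it)^{-1/k}\in\Sigma\Big(\frac\pi{2k}\Big),
\]
and
\[
B_r=\E\,\fS_r^D(y^k\xi'')\,v(\beta y^kZ^k)^r,\qquad B_r^*=\E\,\fS_r(y^k\xi'')\,v(\beta y^kZ^k)^r.
\]
Lemma \ref{lem:largeprimes} gives
\begin{equation}\label{eq:B}
B_r=B_r^*+O(R^{-1/25}),\qquad|B_r^*|\le1,\qquad B_r^*\in\Sigma\Big(\frac{\pi r}{2k}\Big).
\end{equation}
Let $\xi_p$ denote the $p$-part of $\xi$. We claim that, for every $m\in\mathcal N\cap[1,M]$,
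\begin{equation}\label{eq:Phim}
\Phi_m(\alpha)=\prod_{p\mid W}\widehat w_p(m^k\xi_p)\prod_{i=1}^\ell B_{r_i}+O(R^{-s/6}).
\end{equation}

First suppose that $\den(m^k\xi)>Q^2$. Then $\den(m^k\xi')>Q>kW$, so the main term vanishes by \eqref{eq:support}. The fraction $m^k\xi$ is at distance at least $Q^{-2}M^{-k}>2QM^k(YZ)^{-k}$ from every fraction with denominator at most $Q$. So $m$ is minor, and \eqref{eq:Phim} follows from \eqref{eq:minor}.

Now suppose that $q=\den(m^k\xi)\le Q^2$. Fix $y$ and one term $\Delta_{r,d}$ of $\Omega_r$. The function
\begin{equation}\label{eq:periodic}
W^r\one_{\bz\equiv\ba\ (W)}\,\Delta_{r,d}(\bz)\,e\big(m^ky^k\xi F(\bz)\big)
\end{equation}
is $O(D^3)$ and is periodic modulo $q_1=Wdq$. The function $h(x)=\psi(x)e(\beta y^kZ^kx^k)$ has total variation $O(Q)$ on $[0,\infty)$. So for each class $z_0$ modulo $q_1$,
\[
\frac{q_1m}Z\sum_{z\ge1,\ z\equiv z_0\ (q_1)}h\Big(\frac{mz}Z\Big)=v(\beta y^kZ^k)+O\Big(\frac{q_1mQ}Z\Big)=v(\beta y^kZ^k)+O\Big(\frac{DM}Q\Big).
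\]
By the Chinese remainder theorem, the mean of \eqref{eq:periodic} is a product of two factors. The first is the mean of $e(m^k\xi'F(y\bz))$ over $\bz\equiv\ba\pmod W$. It does not depend on $y$, because $y\equiv1\pmod W$; call it $\mathfrak s(m,\ba)$. The second factor, summed over $d$, is $\fS_r^D(m^ky^k\xi'')=\fS_r^D(y^k\xi'')$. Summing over $d$ and averaging over $y$, we obtain
\[
T_r(\alpha;m,\ba)=\mathfrak s(m,\ba)B_r+O(D^5M/Q)=\mathfrak s(m,\ba)B_r+O(R^{-k}).
\]
The main term is $O(1)$, and $\sum_\ba w(\ba)\prod_i\mathfrak s(m,\ba_i)=\prod_{p\mid W}\widehat w_p(m^k\xi_p)$. Multiplying over the blocks therefore proves \eqref{eq:Phim}.

Each $w_p$ is invariant under scalar units, so $\widehat w_p(m^k\xi_p)$ depends only on the power of $p$ dividing $m$. We sum \eqref{eq:Phim} against $\omega_m$ and complete the sum using \eqref{eq:tail}. This gives
\begin{equation}\label{eq:final}
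\Phi(\alpha)=\prod_{p\mid W}\widehat\nu_p(\xi_p)\prod_{i=1}^\ell B_{r_i}+O(R^{-\kappa k/6}).
\end{equation}
Taking $\xi=\beta=0$ shows that $\Phi(0)=1+o(1)$.

If $|B_{r_i}^*|\ge R^{-1/30}$ for every $i$, then $B_{r_i}=(1+o(1))B_{r_i}^*$ by \eqref{eq:B}. By Lemma \ref{lem:small}, the main term of \eqref{eq:final} then lies in
\[
\Sigma\Big(\frac\pi6+\frac{\pi s}{2k}+o(1)\Big)\subset\Sigma\Big(\frac\pi2\Big),
\]
so its real part is nonnegative.

Otherwise $|B_{r_i}^*|<R^{-1/30}$ for some $i$, and we show that all the blocks are small. The terms in the average $B_r^*$ lie in $\Sigma(\pi/6)$, and $y\asymp Y$. Hence
\[
|B_r^*|\asymp|v(\beta Y^kZ^k)|^r\,\E\,\fS_r(y^k\xi'').
\]
Since $\fS_2=\fS_3$ takes values in $[0,1]$ and $|v|\le1$, it follows that $|B_2^*|^{3/2}\ll|B_3^*|\ll|B_2^*|$. Thus $B_{r_i}\ll R^{-1/45}$ for every $i$. The main term of \eqref{eq:final} is then $\ll R^{-\ell/45}\le R^{-s/135}$.

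This proves \eqref{eq:goal}, and with it Theorems \ref{thm:vdc} and \ref{thm:main}. \qed

\section{The lower bounds of Theorem \ref{thm:lower}}

For (a), let $n=x_1^k+\dots+x_s^k\in\Aks$ and $p\in\cP$. Let $p^u$ be the largest power of $p$ dividing every $x_i$. By Fermat's little theorem,
\begin{equation}\label{eq:digit}
n\equiv jp^{ku}\pmod{p^{ku+1}}\qquad\text{for some }1\le j\le s<p.
\end{equation}
Let $d_{p,i}(a)$ be the digit of $p^{ki}$ in the base $p$ expansion of $a$. By \eqref{eq:digit}, no two integers whose digits $d_{p,i}$ all vanish can differ by an element of $\Aks$. There are $\gg_kN^{1-1/k}$ such integers in $[N]$, which gives the first term in the minimum.

For the second term, it is enough to treat $N=\prod_{p\in\cP}p^{kL}$ with $L\in\N$. Let $B$ be the set of $a\in[N]$ with $d_{p,i}(a)<p-s$ for all $p\in\cP$ and $0\le i<L$. By the Chinese remainder theorem, $|B|=N\prod_{p\in\cP}(1-s/p)^L$. Following the idea of \cite{Kra}, define
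\[
h_p(a)=\sum_{i=0}^{L-1}d_{p,i}(a)\,p^{L-1-i},\qquad h(a)=\sum_{p\in\cP}h_p(a).
\]
Suppose that $a,a+n\in B$ with $n\in\Aks$, and let $u=u(p)$ be as above. If $u\ge L$, then $h_p(a+n)=h_p(a)$. If $u<L$, then adding $n$ leaves the digits $d_{p,i}$ with $i<u$ unchanged and increases $d_{p,u}$ by $j$. So $h_p(a+n)>h_p(a)$. Since $0<n<N$, the second case occurs for some $p$. Hence $h(a+n)>h(a)$, and every level set of $h$ in $B$ avoids the differences $\Aks$. As $h$ takes at most $|\cP|(k+1)^L$ values,
\[
D_{k,s}(N)\ge\frac N{|\cP|}\Big(\frac1{k+1}\prod_{p\in\cP}\frac{p-s}p\Big)^L.
\]
This is the stated bound.

For (b), choose a prime $p\equiv2\pmod k$ with $2N^{1/k}<p\ll_kN^{1/k}$. Then $\gcd(k,p-1)=1$, so $x\mapsto x^k$ is injective modulo $p$. As $k$ is odd, $p\mid x^k+y^k$ implies $p\mid x+y$. This is impossible when $x,y\ge1$ and $x^k+y^k\le N$. So the multiples of $p$ in $[N]$ have no difference in $\mathcal A_{k,2}$. \qed

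\end{document}
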